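# Localisation of height functions in every dimension d ≥ 3, and logarithmic delocalisation of Lipschitz functions on ℤ²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isotropic convex height function model on $\mathbb Z^d$, $d\ge3$, is localised at slope zero, and that so are uniform graph homomorphisms. It follows that proper 3-colourings of $\mathbb Z^d$ have several Gibbs measures of maximal entropy for every $d\ge3$. On $\mathbb Z^2$, we prove that uniform integer-valued $M$-Lipschitz functions have logarithmic variance for every $M\ge1$.

## 1. Introduction

### Models

A *potential* is an even convex function $V$ from $\mathbb Z$ or $\mathbb R$ to $[0,\infty]$ with $V(0)=0$, which is not identically zero and is finite at some nonzero point. It gives integer or real heights on $\mathbb Z^d$ the weight $\exp(-\sum_{x\sim y}V(h_x-h_y))$. The choice $V(t)=\infty\cdot1_{|t|>M}$ gives *uniform $M$-Lipschitz functions*. For real heights this is the *hammock potential*.

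The *homomorphism model* is uniform on integer functions with $|h_x-h_y|=1$ on edges and $h_0$ even. *Invariant* means translation-invariant, or invariant under even translations in the case of homomorphisms.

Our starting point is Lammers's random walk on height functions of a torus [L1]. That paper treats surfaces with few fractures. It leaves open the dense regime, such as $\mathbf p=\mathbf n$, and asks how the stationary law is related to the six-vertex model.

For $\mathbf p=\mathbf n$, a stationary step of the walk is a uniform pair of homomorphisms $(f,g)$ with $|f-g|\equiv1$, modulo constants. Then $h=\min(f,g)$ is a uniform 1-Lipschitz function. Indeed, one recovers $\{f,g\}$ by rounding $h_x$ up to the parity of $x$ and to the opposite parity (Yadin's bijection, see [P]). The basic question about this surface, as about all the models above, is whether it is localised or rough.

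### Previous results

**Dimension $d\ge3$.** Sheffield conjectured localisation for general convex potentials [Sh, §10.2.2]. At slope zero this was known only in special cases; see [AGP] for a recent account.

- For integer heights, these include low temperatures, the Gaussian and solid-on-solid models [GöM, BFL], and positive definite weights [EL].
- For homomorphisms and uniform 1-Lipschitz functions, localisation was known for sufficiently large $d$ [P].
- For real heights, large classes of potentials are covered by [BLL, MaP, Se]. The hammock potential, raised in [BLL], is not.
- Symmetry breaking for 3-colourings (Kotecký's conjecture) was known for sufficiently large $d$ [P, GKRS, FeS].

**Dimension $d=2$.** Logarithmic delocalisation is known for the high-temperature Gaussian and solid-on-solid models [FrS] and for homomorphisms [CPST, DHLRR]. It is also known for 1-Lipschitz functions on the triangular and honeycomb lattices [GlM, K]. Uniform integer $M$-Lipschitz functions delocalise on periodic planar graphs of maximum degree three [L2]. That argument fails on $\mathbb Z^2$, where the relevant paths can cross at a vertex. To my knowledge, even qualitative delocalisation on $\mathbb Z^2$ was open for every $M$.

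### New results

**Theorem 1.** Let $d\ge3$. For every potential, and for the homomorphism model, there is an invariant Gibbs measure $\mu$ on $\mathbb Z^d$ with $\mu(|h_0|)<\infty$ and
$$\operatorname{Var}_\mu(h_0)\le C_d\,\mu\big((h_{e_1}-h_0)^2\big).$$
The constant depends only on $d$. In particular, the variance is at most $C_dM^2$ for integer or real $M$-Lipschitz functions.

Taking an ergodic component proves the isotropic zero-slope case of Sheffield's conjecture, with localisation defined as in [AGP].

**Theorem 2.** Let $d\ge3$.

(a) Let $\Lambda$ be a finite set whose outer boundary consists of even vertices. A uniform homomorphism vanishing on that boundary satisfies $\mathbb E h_x^2\le C_d$ for all $x\in\Lambda$.

(b) Proper 3-colourings of $\mathbb Z^d$ have three mutually singular Gibbs measures of maximal entropy. They are ergodic under even translations and are permuted by rotation of the colours.

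For integer $M$-Lipschitz functions on $\mathbb Z^2$, there is a unique ergodic gradient Gibbs measure $\nu_M$ of slope zero [Sh, Theorem 9.1.1].

**Theorem 3.** There are absolute constants $c,C>0$ such that, for all $M\ge1$ and $x\in\mathbb Z^2$,
$$c\log(1+|x|)\le \nu_M\big((h_x-h_0)^2\big)\le CM^2\log(1+|x|).$$
The model has no invariant Gibbs measure. The measure $\nu_M$ is the local limit of the uniform gradient measures on large even tori.

Thus the stationary surface of Lammers's walk with $d=2$ and $\mathbf p=\mathbf n$ is logarithmically rough, like square ice. We do not determine the diffusivity of that walk, and we do not treat nonzero slopes.

### Tools and credit

The proofs have two main ingredients.

The first is an infrared bound that needs no Gaussian domination (Section 3). The monotonicity properties behind it come from the sliding-scale bound of Aizenman and Duminil-Copin [ADC]. We observe that these properties alone imply an infrared bound, and that maximal Gibbs measures have the required reflection symmetries.

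The second is a crossing inequality that replaces planarity (Section 5). Its proof uses cluster reflections, as in [Sh, CP, LO], and local modifications in the spirit of [AG].

Besides the uniqueness of $\nu_M$ and textbook facts, we use two published results, both only for Theorem 3.

- **[Sh; see also LO].** An ergodic Gibbs measure for integer $M$-Lipschitz functions has log-concave one-point marginals, hence finite variance.
- **[KT, Theorem 1].** Let $\mathcal C(m,n)$ be the event of a horizontal open crossing of $[-m,m]\times[-n,n]$. There is an increasing homeomorphism $\Psi$ of $[0,1]$ such that $\mathbb P(\mathcal C(8r,r))\ge\Psi(\mathbb P(\mathcal C(r,8r)))$. This holds for all $r\ge1$ and every positively associated bond percolation invariant under the symmetries of $\mathbb Z^2$.

## 2. Regularised measures

Heights are integers from now on, except in §4.2. Fix $\varepsilon\in(0,1]$. For even $K$, impose $|h_x|\le K$ and multiply the weight by $\exp(-\varepsilon\sum_x h_x^2)$.

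Let $\psi(K)=\lim|\Lambda|^{-1}\log Z^{\rm free}_\Lambda$ be the pressure, taken along cubes. It is non-decreasing in $K$ and bounded by $\log\sum_je^{-\varepsilon j^2}$. We may therefore fix an even $K\ge\varepsilon^{-2}$ with
$$\psi(K+2)-\psi(K)\le\varepsilon/4 .$$

Let $\mu_\Lambda$ be the finite-volume measure with the highest boundary condition, namely $K$ (or $K-1$ at odd sites, for homomorphisms). Let $Z_\Lambda$ be its partition function. Taking the maximum of a configuration with a ramp of slope one descending from the boundary changes only a layer of bounded width. Hence $|\Lambda|^{-1}\log Z_\Lambda\to\psi(K)$.

The weights satisfy the FKG lattice condition. As usual, $\mu_\Lambda$ decreases along any exhaustion to the maximal Gibbs measure $\mu_\varepsilon$. The spatial averages of $\mu_\Lambda$ over cubes have the same limit. The measure $\mu_\varepsilon$ is positively associated, tail trivial, and invariant under lattice symmetries (those preserving parity, for homomorphisms). It stochastically dominates its image under $h\mapsto-h$.

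**Lemma 4.**

(a) Let $\vartheta$ be the reflection in $\{x_1=m\}$ or $\{x_1-x_2=m\}$, where $m\in\mathbb Z$. If $F$ is a local function of the heights in one closed half-space, then $\mu_\varepsilon(F\cdot\overline{F\circ\vartheta})\ge0$.

(b) For $t\in\{1,2\}$ and every cube $B$,
$$\mu_\varepsilon\Big(\exp\Big(2\varepsilon t\sum_{x\in B}h_x\Big)\Big)\le\exp\big(\varepsilon|B|(t^2+\tfrac14)\big).\tag{2.1}$$
For homomorphisms we require $t=2$ and even side length. In all models, $0\le\mu_\varepsilon(h_x)\le3$.

(c) For a potential $V$, a function $U\ge0$, and an integer $1\le j\le K$,
$$\mu_\varepsilon\big(U(h_{e_1}-h_0)\big)\le\log\sum_te^{U(t)-V(t)}-\log j+dV(j)+\varepsilon j^2.\tag{2.2}$$

*Proof.* (a) No edge joins the two open half-spaces. In a $\vartheta$-symmetric domain, the two halves are therefore independent and identically distributed, up to reflection, given the heights on the hyperplane. Let such domains increase to $\mathbb Z^d$.

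(b) Complete the square and shift all heights by $-t$. For large cubes $\Lambda$ this gives
$$\mu_\Lambda\big(e^{2\varepsilon t\sum_\Lambda h}\big)\le\exp\big(|\Lambda|(\varepsilon t^2+\psi(K+2)-\psi(K)+o(1))\big).$$
The same bound holds for $\mu_\varepsilon$, which is dominated by $\mu_\Lambda$. Tile $\Lambda$ by translates of $B$ and use positive association to obtain (2.1). The means are nonnegative because $h$ dominates $-h$. Jensen's inequality in (2.1), with $t=2$ and side length $2$, bounds them by $3$.

(c) Discard all interactions except those in direction $e_1$, and sum along rows. This gives
$$\mu_\Lambda\Big(\exp\sum_{x\in\Lambda}U(h_x-h_{x-e_1})\Big)\le Z_\Lambda^{-1}\Big(\sum_te^{U(t)-V(t)}\Big)^{|\Lambda|}.$$
Restricting heights to $\{1,\dots,j\}$ shows that $\psi(K)\ge\log j-dV(j)-\varepsilon j^2$. Apply Jensen's inequality and let $\Lambda$ grow. ∎

## 3. An infrared bound from reflections alone

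**Proposition 5.** Let $d\ge2$ and $F:\mathbb Z\to\mathbb R$. Put $G(x)=\operatorname{Cov}_{\mu_\varepsilon}(F(h_0),F(h_{2x}))$. Then $G(x)=\int_{[-\pi,\pi]^d}e^{ip\cdot x}S(p)\,dp$ with $S\ge0$. There is a non-decreasing function $s:(0,\pi)\to[0,\infty]$ such that, for almost every $p$,
$$S(p)\le \frac{s(t)}{\min(t,\|p\|_\infty)^2}\qquad(0<t<\pi),\tag{3.1}$$
$$S(p)\ge2^{1-d}\,\frac{s(\|p\|_1)}{\|p\|_1^2}\qquad(\|p\|_1<\pi/2).\tag{3.2}$$
Consequently,
$$S(p)\le C_d\,|p|^{-2}\,\mu_\varepsilon\big((F(h_0)-F(h_{2e_1}))^2\big).\tag{3.3}$$

*Proof.* Let $\sigma$ be the spectral measure of $G$. It is invariant under permutations and sign changes of the coordinates. Tail triviality gives $G(x)\to0$ as $|x|\to\infty$.

*Coordinate directions.* Write $p=(\theta,q)$ with $\theta=p_1$. For a trigonometric polynomial $\phi(q)$, put $g(j)=\int e^{ij\theta}|\phi(q)|^2d\sigma$. This sequence is even and tends to zero.

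Apply Lemma 4(a) to linear combinations of the centred variables $F(h_{2x})$, with the hyperplanes $\{x_1=0\}$ and $\{x_1=-1\}$. It shows that both $(g(j+l))_{j,l\ge0}$ and $(g(j+l+1))_{j,l\ge0}$ are positive semidefinite. By the Stieltjes moment theorem, $g(j)=\int_{[0,1)}\lambda^{|j|}d\rho(\lambda)$ for a positive measure $\rho$.

The $\theta$-marginal of $|\phi|^2\sigma$ therefore has a density that is a mixture of the kernels
$$\frac{1-\lambda^2}{(1-\lambda)^2+2\lambda(1-\cos\theta)}.$$
Each kernel is non-increasing on $(0,\pi]$, and its product with $\theta^2$ is non-decreasing. The functions $|\phi|^2$ are dense among nonnegative continuous functions. So, first for product sets and then for all Borel sets $A$,
$$\sigma(A+(t,0))\le\sigma(A)\le\sup_{(\theta,q)\in A}\Big(\frac{\theta+t}{\theta}\Big)^2\sigma(A+(t,0)),\tag{3.4}$$
provided $t\ge0$ and both sets lie in $\{0<\theta\le\pi\}$. Also, $\sigma$ gives no mass to the hyperplanes $p_i\in\{0,\pi\}$.

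Let $I_\delta=(0,\delta]^d$ with $\delta$ dyadic. For $p\in[0,\pi)^d$, the first inequality in (3.4) shows that $\delta^{-d}\sigma(p+I_\delta)$ increases as $\delta\downarrow0$. Call the limit $S(p)$. It is non-increasing in each coordinate. It is locally bounded on $(0,\pi)^d$, because $\sigma(p+I_\delta)\prod_i\lfloor p_i/\delta\rfloor\le G(0)$. Hence $S$, extended by symmetry, is a density for $\sigma$.

By the second inequality in (3.4), $s(t):=t^2S(te_1)$ is non-decreasing. Together with $S(p)\le S(\|p\|_\infty e_1)$, this proves (3.1).

*Diagonal directions.* Push $\sigma$ forward by the two-to-one torus map
$$p\mapsto(\theta,q)=(p_1-p_2;\ p_1+p_2,p_3,\dots,p_d).$$
The argument above, with the hyperplanes $\{x_1-x_2=0\}$ and $\{x_1-x_2=-2\}$, proves (3.4) for the image measure.

Suppose that $0\le p_2<p_1$ and $p_1+p_2<\pi/2$. Put $p'=(p_1+p_2,0,p_3,\dots,p_d)$. For small $\delta$,
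$$\sigma(p'+I_\delta)\le\sigma(p+I_\delta)+\sigma(p+\pi e_1+\pi e_2+I_\delta)\le2\sigma(p+I_\delta).$$
The first inequality is (3.4) for the image measure, with $t=2p_2$. The second uses evenness, coordinatewise monotonicity, and $\pi-p_i-\delta\ge p_i$ for $i=1,2$. Thus $S(p')\le2S(p)$. Merging the coordinates into the largest one, one at a time, proves (3.2).

Finally, integrating (3.2) over $1\le\|p\|_1<\pi/2$ gives
$$G(0)-G(e_1)=\int(1-\cos p_1)S(p)\,dp\ge c_d\,s(1).$$
Inserting this in (3.1) with $t=1$ proves (3.3). ∎

## 4. Dimension at least three

### 4.1. Theorem 1 for integer heights

Since $|p|^{-2}$ is integrable when $d\ge3$, (3.3) gives
$$\operatorname{Var}_{\mu_\varepsilon}F(h_0)\le C_d\,\mu_\varepsilon\big((F(h_0)-F(h_{2e_1}))^2\big).\tag{4.1}$$
Take $F=1_{(t,\infty)}$ and sum over $t\in\mathbb Z$. The left side sums to $\frac12\mathbb E|h_0-h_0'|$, where $h_0'$ is an independent copy of $h_0$. Since the mean lies in $[0,3]$,
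$$\mu_\varepsilon(|h_0|)\le3+4C_d\,\mu_\varepsilon(|h_{e_1}-h_0|).\tag{4.2}$$

The right side is bounded uniformly in $\varepsilon$. This is trivial for homomorphisms. For a potential, which grows at least linearly, use (2.2) with $j=1$ and $U(t)=c|t|$ for small $c$.

So $\mu_\varepsilon$ has a subsequential local limit $\mu$ as $\varepsilon\to0$. Since $K\to\infty$, this is an invariant Gibbs measure of the original model, and $\mu(|h_0|)<\infty$. Inequality (4.1) passes to the limit for bounded $F$. Applying it to truncations of the identity proves the variance bound. ∎

### 4.2. Theorem 1 for real heights

Let $(-M,M)$ be the interior of $\{V<\infty\}$, and fix $0<\delta<M$. Apply §4.1 to the potential $V(\cdot/N)$ on $\mathbb Z$ and divide the heights by $N$. Call the resulting measure $\mu^N$.

For small $c>0$ and $L<\infty$, put
$$U(t)=c|t|+\min\Big(L,\ \tfrac12\log^+\tfrac1{(M-|t|)^+}\Big),$$
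omitting the second term if $M=\infty$. Inequality (2.2) with $j=\lfloor\delta N\rfloor$ gives
$$\limsup_N\mu^N\big(U(h_{e_1}-h_0)\big)\le\log\int e^{U-V}-\log\delta+dV(\delta).$$
This is bounded uniformly in $L$. By (2.2) and (4.2), $\mu^N(|h_0|)$ is also bounded. So there is a subsequential weak limit $\mu$, and under $\mu$ all gradients lie in $(-M,M)$ almost surely.

For boundary conditions with this property, the continuous partition function is positive. Along converging boundary conditions, the discrete Gibbs kernels are ratios of Riemann sums and converge to the continuous kernel. Hence $\mu$ is an invariant Gibbs measure. Inequality (4.1) passes to the limit for bounded continuous $F$, and truncation finishes the proof. ∎

### 4.3. Proof of Theorem 2

(a) We use the FKG inequality for absolute values from [BHM]. In a large cube with the highest boundary condition, $\varphi=|h|$ has weight $2^{k(\varphi)}e^{-\varepsilon\sum\varphi_x^2}$. Here $k(\varphi)$ counts the components of $\{\varphi>0\}$ that do not reach the boundary.

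Odd vertices always belong to $\{\varphi>0\}$, and each even vertex in this set joins its neighbours. Therefore $k$ is supermodular, and $\varphi$ satisfies the FKG inequality. Conditioning on the decreasing event $\varphi|_{\partial\Lambda}=0$ lowers the mean of $h_x^2$. So the regularised zero-boundary measure has $\mathbb Eh_x^2\le\mu_\varepsilon(h_x^2)\le C_d$, by (4.1) and Lemma 4(b). Let $\varepsilon\to0$.

(b) A proper colouring of a cube, or of $\mathbb Z^d$, equals $h\bmod3$ for a homomorphism $h$ that is unique up to an additive constant. Hence Gibbs measures for homomorphisms project to Gibbs measures for colourings.

Let $H$ be the topological entropy of colourings. Some choice of values on the faces of $[0,n]^d$, with $h_0=0$, has at least $\exp(Hn^d-Cn^{d-1})$ extensions. Reflect these values periodically and fill the cells independently. For $K\ge dn$ this gives $\psi(K)\ge H-C/n-\varepsilon(dn)^2$. Thus $\liminf_{\varepsilon\to0}\psi(K)\ge H$.

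The entropy of $h\bmod3$ under $\mu_\Lambda$ is $\log Z_\Lambda+\varepsilon\mu_\Lambda(\sum h_x^2)\ge\log Z_\Lambda$. By subadditivity and concavity of entropy, its entropy per site under $\mu_\varepsilon$ is at least $\psi(K)$. By upper semicontinuity, its entropy per site under $\mu$ is $H$. The same holds for almost every ergodic component of $\mu$. Fix such a component, with integrable heights.

The colouring determines $h-h_0$, and hence also
$$\Theta=(\text{colour of }0)+\lim_{\Lambda}|\Lambda|^{-1}\sum_{x\in\Lambda}(h_x-h_0)\in\mathbb R/3\mathbb Z .$$
By the ergodic theorem, $\Theta$ is almost surely constant. Rotating the colours adds $1$ to $\Theta$. The three rotated measures are therefore mutually singular. ∎

## 5. A crossing inequality on ℤ²

From now on $d=2$, functions are integer $M$-Lipschitz, and $\Lambda_n=[-n,n]^2$. For $a\in\frac12\mathbb Z$ define the edge sets
$$\omega^{>a}=\{xy:h_x+h_y-2a>M\},\qquad\omega^{<a}=\{xy:h_x+h_y-2a<-M\}.$$
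Their endpoints have heights $>a$ and $<a$, respectively. Their union is $\{xy:|h_x-a|+|h_y-a|>M\}$. Replacing $h$ by $2a-h$ on any clusters of this union therefore preserves both the union and the Lipschitz property. We call this *reflecting* those clusters.

Put
$$\omega^+=\omega^{>-1/2}=\{h_x+h_y\ge M\},\qquad\omega^-=\omega^{<1/2}=\{h_x+h_y\le-M\}.$$
The remaining edges are *neutral*. Paths of $\omega^+$ and $\omega^-$ can cross at a vertex of height zero. We show that their crossing probabilities behave as if they could not.

For $n>10$ define three events:

- $\mathcal H$: $\omega^+$ crosses $[-n,n]\times[-n+10,n-10]$ horizontally.
- $\mathcal V$: $\omega^-$ crosses $[-n+10,n-10]\times[-n,n]$ vertically.
- $\mathcal G$: every component of $\{|h|>M\}$ that meets $\Lambda_n$ has $\ell^\infty$-diameter less than $2n$.

**Proposition 6.** Every Gibbs measure $\mu$ of the regularised model satisfies
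$$\mu(\mathcal H)+\mu(\mathcal V)\le1+\mu(\mathcal G^c).$$

We repeatedly use one consequence of the Gibbs property. Suppose that an injection changes finitely many heights, respects $|h|\le K$, and does not increase $\sum h_x^2$. Then its image is at least as likely as its domain.

### 5.1. The colourings

Consider the triangulation whose *sites* are the vertices, edges and faces of $\mathbb Z^2$, placed at their centres. Each edge is adjacent to its two endpoints, its two faces, and the four perpendicular edges that share an endpoint with it.

For a black and white colouring of the sites, let Cross be the event of a black left–right crossing of $\Lambda_n$. Its complement is the event of a white top–bottom crossing.

Vertices in $\Lambda_{n-10}$ are *free*. Every other vertex $v$ has a fixed colour: black if $|v_2|\le n-10$, and white otherwise. The *level* of a site is the sum of its coordinates. We sweep a diagonal line of level $k\in\mathbb Z$ across the square, using the following rules.

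- Edges of $\omega^+$ are black, and edges of $\omega^-$ are white.
- Below level $k$, neutral edges and faces are black, and free vertices are white.
- Above level $k$, neutral edges and faces are white, and free vertices are black.

Throughout, $\{e,f\}=\{e_1,e_2\}$. When $M=1$, a neutral edge $\{z,z+e\}$ has both heights zero, and we make two exceptions. There are no exceptions when $M\ge2$.

- **(E1)** At level $k+\frac12$, the edge is black if $h(z-f)\ge0$ and $h(z+e+f)=1$.
- **(E2)** At level $k-\frac12$, the edge is white if $h(z-f)=-1$ and $h(z+e+f)\le0$.

A free vertex $v$ of level $k$ is *contested* if, for one choice of $e$ (necessarily unique),
$$h(v)=0,\quad h(v+e)=M,\quad h(v-f)=-M,\quad h(v-e)>-M,\quad h(v+f)<M.$$
It is then *governed* by the face $Q$ with bottom corner $x=v-e$, top corner $y=v+f$, and side corners $v$ and $v^*=v-e+f$.

Give each face an independent fair bit $\xi_Q$, and let $\mathbb P$ be the joint law of $h$ and the bits. We complete the colouring at level $k$ in four ways.

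| Colouring | Faces and uncontested free vertices | A contested vertex is black if and only if |
|---|---|---|
| $X_k$ | white | $h(x)=M$ |
| $Y_k$ | white | $h(v^*)>0$, or $h(v^*)=0$ and $\xi_Q=1$ |
| $Y_k^*$ | black | as for $Y_k$ |
| $X_k^*$ | black | $h(y)>-M$ |

Write $[X]$ for the probability of $\mathcal G\cap\mathrm{Cross}$ in the colouring $X$. We will prove
$$[X_{k-1}^*]\le[X_k]\le[Y_k]\le[Y_k^*]\le[X_k^*].\tag{5.1}$$
For very negative $k$, $\mathcal H$ implies Cross. For very positive $k$, $\mathcal V$ prevents it. So (5.1) gives $\mu(\mathcal H\cap\mathcal G)\le\mu(\mathcal V^c)$, which proves the proposition.

The third inequality in (5.1) is immediate.

The fourth follows from the second by symmetry. Reflect the plane in the line of level $k$, negate the heights, flip the bits, and exchange black and white. This turns $X_k^*,Y_k^*$ into $X_k,Y_k$, and white crossings into black crossings. Our proof of the second inequality does not depend on the Gibbs measure, the position of the square, the crossing direction, or the fixed colours.

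### 5.2. The first inequality

Call $X_{k-1}^*$ the old colouring and $X_k$ the new one. No face changes colour. No edge turns from black to white, because (E1) and (E2) are incompatible. Only free vertices of levels $k-1$ and $k$ can turn white.

A black path through such a vertex $v$ can be rerouted along the edges at $v$, with one possible exception. The exception is that the edges $\{v,v\pm e\}$ are black in the old colouring and the edges $\{v,v\pm f\}$ are white in the new one. We show that this cannot happen.

If $\{v,v+e\}$ were neutral, it would be black by (E1). Then $v$ would have level $k-1$ and $h(v-f)\ge0$, so $\{v-f,v\}$ would be black in the new colouring. Thus $\{v,v+e\}\in\omega^+$.

This rules out (E2) for $\{v-f,v\}$, so that edge lies in $\omega^-$. Hence $h(v)=0$, $h(v+e)=M$ and $h(v-f)=-M$. The colours of the other two edges give $h(v-e)>-M$ and $h(v+f)<M$. So $v$ is contested, and neither exception applies to those two edges.

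If $v$ has level $k$, it follows that $\{v-e,v\}\in\omega^+$. Then $h(v-e)=M$, and $v$ is black in the new colouring. If $v$ has level $k-1$, it follows that $\{v,v+f\}\in\omega^-$. Then $h(v+f)=-M$, and $v$ was white in the old colouring. Both conclusions are contradictions.

### 5.3. Three moves

It remains to prove $[X_k]\le[Y_k]$. A *hybrid* agrees with these colourings except at contested vertices. In a hybrid, each face of level $k$ applies the $X$-rule, applies the $Y$-rule, or prescribes one colour to the vertices it governs.

The following injective moves preserve $\mathcal G$ and do not increase any $|h_z|$.

**(R)** *Let $h\in\mathcal G$, $z\in\Lambda_n$, and $M\le a<h(z)$ with $a\in\frac12\mathbb Z$. Reflecting the cluster $C$ of $z$ in $\omega^{>a}$ does not change whether Cross holds, in any hybrid. The same is true for the cluster in $\omega^{<a}$ when $h(z)<a\le-M$.*

Consider the positive case. Edges with exactly one endpoint in $C$ lie in $\omega^+$ both before and after the reflection, since their height sums are at least $2a-M$. Call an edge *inner* if both its endpoints lie in $C$.

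Only inner edges and vertices of $C$ can change colour. Indeed, neighbours of zeros lie outside $C$, so exceptions and contested vertices outside $C$ are unchanged. If $v\notin C$ is contested and $v^*\in C$, then $v^*y\in\omega^+$ and $h(y)<M$. This forces $h(v^*)>0$ both before and after.

A white path cannot pass from an inner edge to an edge disjoint from $C$. It would have to do so across a face whose other two edges lie in $\omega^+$. But the two pairs of opposite edges of a face have the same total height sum. So one of the two white edges would lie in $\omega^+$.

Since $C$ has diameter less than $2n$, a white crossing uses no inner edge and no vertex of $C$, either before or after. This proves the positive case. For the negative case, exchange the colours and use $x$ in place of $y$.

**(L)** *Lower a vertex $z$ of level less than $k$ from $M$ to an admissible value in $[0,M)$. This affects no colour, except through the $X$-rule of the face with bottom corner $z$.*

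All neighbours of $z$ are nonnegative, so its edges stay black. The other rules do not distinguish nonnegative values of $h(z)$.

**(U)** *For $M=1$, raise a vertex of level $k+1$ from $-1$ to $0$, if this is admissible. This affects no colour.*

The vertex has no positive neighbour, so its edges stay white. The other rules do not distinguish the two values.

Now switch the faces of level $k$ from the $X$-rule to the $Y$-rule, one at a time, in their order along the line. Let $\Delta_Q$ be the change in the indicator of $\mathcal G\cap\mathrm{Cross}$ when $Q$ is switched. We must prove that $\sum_Q\mathbb E\Delta_Q\ge0$.

Suppose that $Q$ governs $v$. If $h(v^*)>0$, then $\Delta_Q\ge0$. If $h(v^*)<0$, then $h(x)<M$ and $\Delta_Q=0$.

Let $\mathrm{Piv}_Q$ be the event that $\mathcal G$ holds, both side corners of $Q$ have height zero, and Cross holds when $Q$ prescribes black but not when it prescribes white. When both side corners are zero, the average of $\Delta_Q$ over $\xi_Q$ is
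$$1_{\mathrm{Piv}_Q}\big(\tfrac12-1_{h(x)=M}\big).\tag{5.2}$$

### 5.4. The case M ≥ 2

Split $\mathrm{Piv}_Q$ according to the set of vertices that $Q$ governs, and let $v=x+e$ be one of them. Suppose that $h(x)=M$. Then $h(x-f)=0$, because $x-f$ is adjacent to both $x$ and $v-f$. So three neighbours of $x$ have height zero. Let $z=x-e$ be the fourth.

- If $h(z)<2M$, lower $h(x)$ to $M-1$.
- If $h(z)=2M$, apply (R) at $z$ with $a=M$, which makes $h(z)=0$. Then lower $h(x)$ to $M-2$.

This injects $\mathrm{Piv}_Q\cap\{h(x)=M\}$ into $\mathrm{Piv}_Q\cap\{h(x)<M\}$. By (5.2), $\mathbb E\Delta_Q\ge0$.

### 5.5. The case M = 1

Let $R_Q$ be the event that both side corners of $Q$ are zero and no neighbour of $x$ has height $2$. Move (L) and (5.2) give $\mathbb E[\Delta_Q;R_Q]\ge0$.

For a vertex $b$ of level $k$, put
$$D_b=\{h(b)=1\}\cup\{h(b)=0,\ h(b-e_1-e_2)=2\}.$$
Suppose that $\Delta_Q\ne0$ and $Q$ governs $v$. Then $D_v$ fails, since $h(v)=0$ and $h(v-f)=-1$. Moreover, exactly one of $R_Q$ and $D_{v^*}$ holds. It therefore suffices to prove
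$$\mathbb E[\Delta_Q+\Delta_{Q'};D_b]\ge0,\tag{5.3}$$
where $Q,Q'$ are the two consecutive faces of level $k$ with side corner $b$.

Choose coordinates with $b=(1,1)$, and name the nearby vertices as follows, with $z=(0,0)$:
$$\begin{matrix}
&(1,3)&&\\
v'&y'&u&\\
x'&b&y&(3,1)\\
z&x&v&(3,0)\\
w&(1,-1)&(2,-1)&
\end{matrix}$$
The faces $Q$ and $Q'$ have bottom corners $x$ and $x'$. On $D_b$ we have $h(x),h(x')\ge0$, so $b$ is not contested.

Let $\Phi(i,j)$ be the indicator of Cross when $Q$ prescribes colour $i$ and $Q'$ prescribes colour $j$, where $1$ means black. Fix a monotone function $\chi:\{0,1\}^2\to\{0,1\}$ with mean $\bar\chi$, and set
$$\Omega=\mathcal G\cap\{h(x),h(x')\ge0,\ \Phi=\chi\}.$$
We prove (5.3) separately on each such $\Omega$. The *loss* is
$$\big(\chi(1,1)-\bar\chi\big)\,\ell,\qquad\text{where }\ell=\mathbb P(\Omega,\ h(b)=0,\ h(z)=2).$$
The *gain* is the expectation, over $\Omega\cap\{h(b)=1\}$, of the nonnegative quantity
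$$\chi(1,1)-\chi(1_{h(x)=1},1_{h(x')=1}).$$

A constant $\chi$ contributes nothing. By the symmetry between the coordinates, we may assume that $\chi$ depends on $i$. Then $Q$ governs $v$ throughout $\Omega$. In particular, $v$ is free and
$$h(v)=0,\qquad h(3,0)=1,\qquad h(2,-1)=-1.$$

**Step 1: clearing the neighbourhood.** Put
$$A_0=\Omega\cap\{h(b)=0,\ h(x)=h(x')=h(w)=1\}.$$
The Lipschitz condition gives $\ell=\mathbb P(A_0,h(z)=2)$.

Let $A$ be obtained from $A_0$ by restricting finitely many heights to subsets of $\{-1,0,1\}$. For any $q\in\Lambda_n$, move (R) with $a=1$ and $a=\frac32$ injects $A\cap\{h(q)=2\}$ into $A\cap\{h(q)=0\}$ and $A\cap\{h(q)=1\}$, respectively. The same works for negative heights. Hence
$$\mathbb P(A,h(q)=2)\le\tfrac13\mathbb P(A),\qquad\mathbb P(A,h(q)=-2)\le\tfrac13\mathbb P(A).\tag{5.4}$$

In particular, $A_1=A_0\cap\{h(z)\in\{0,1\}\}$ has probability at least $2\ell$.

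On $A_1\cap\{h(y)=-1\}$, move (U) applies at $y$ unless $h(u)=-2$. By (5.4),
$$\mathbb P(A_1,h(y)=0)\ge\tfrac23\,\mathbb P(A_1,h(y)=-1).$$
So $A_2=A_1\cap\{h(y)\ge0\}$ has probability at least $\frac25\mathbb P(A_1)$.

On $A_2\cap\{h(y')=-1\}$, move (U) applies at $y'$ unless $h(1,3)=-2$. In the same way, $A_3=A_2\cap\{h(y')\ge0\}$ satisfies
$$m:=\mathbb P(A_3)\ge\tfrac25\cdot\tfrac25\cdot2\ell=\tfrac8{25}\ell.$$

**Step 2: raising $b$.** On $A_3$ we may raise $h(b)$ to $1$. We claim that this leaves $\Phi$ unchanged.

Only the edges $by$ and $by'$ can change colour. They become black, and the faces adjacent to them are white. So it suffices to show that, before the change, all black edges at $b$, $y$ and $y'$ were already joined by local black paths.

The edges at $x$ and $x'$ form a connected black set, and $by$ and $vy$ are adjacent to that set. There are two further edges at $y$.

- If $yu$ is black, then $h(y)=1$ or $h(u)=1$. So the adjacent edge $by$ is black, either because it lies in $\omega^+$ or by (E1).
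- If the edge from $y$ to $(3,1)$ is black, then the adjacent edge $vy$ is black for the same reason.

This argument uses only $h(x)=1$ and $h(v),h(b),h(y)\ge0$, so it applies equally at $y'$. The claim follows.

After raising $b$ we always lower at least one of $x,x'$ by (L). The combined map is injective, preserves $\Omega$, and does not increase $\sum h^2$.

**Step 3: comparing gain and loss.** Suppose that $\chi$ depends on both variables. Then $Q'$ governs $v'$, so $h(v')=0$ and $h(-1,1)\le0$. After raising $b$ in a configuration of $A_3$, we may lower $x$, or $x'$, or both. The gain is at least
$$m\sum_{i,j}\big(\chi(1,1)-\chi(i,j)\big)=4m\big(\chi(1,1)-\bar\chi\big).$$
Since $4m\ge\ell$, this covers the loss.

Otherwise $\chi(i,j)=i$, and the loss is $\ell/2$. Throughout $A_3$ we may raise $b$ and lower $x$. We may also lower $x'$, unless $h(v')=2$ or $h(-1,1)=2$. Alternatively, we may also lower $w$, unless $h(-1,-1)=2$ or $h(0,-2)=2$.

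By (5.4), each of these two extra options is available on at least a third of $A_3$. The three images are disjoint. So the gain is at least
$$\tfrac53m\ge\tfrac8{15}\ell\ge\tfrac12\ell .$$
This proves (5.3), and with it Proposition 6. ∎

## 6. Proof of Theorem 3

We first find a fluctuation of order one at the single scale $\varepsilon^{-1/2}$. Proposition 5 then transfers it to all smaller scales.

Write $\mu=\mu_\varepsilon$, with $\varepsilon$ small. Let $r$ be the largest even integer with $\varepsilon(6r+1)^2\le1$. All constants $c_i$ below are positive and absolute.

Let $O_a$ be the event that no path of $\omega^{<a}$ joins $\Lambda_r$ to the boundary of $\Lambda_{3r}$. It is implied by four rotated translates of the event $\omega^{<a}\notin\mathcal C(r,8r)$. By [KT] and positive association,
$$\mu\big(\omega^{<a}\in\mathcal C(8r,r)\big)\le1-\eta\quad\Longrightarrow\quad\mu(O_a)\ge\big(1-\Psi^{-1}(1-\eta)\big)^4.\tag{6.1}$$

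**Step 1: $\mu(O_{1/2})\ge c_1$.** Let $1-\eta=\mu(\omega^-\in\mathcal C(8r,r))$. The same crossing is at least as likely for $\omega^+$, because $h$ dominates $-h$. Take $n=4r$. Then $\mu(\mathcal H),\mu(\mathcal V)\ge1-\eta$.

Cut $\Lambda_{8r}$ into eight horizontal strips of width $2r$, and likewise into eight vertical strips. If $\mathcal G$ fails, a path in $\{h>M\}$ or in $\{h<-M\}$ crosses one of these strips in the short direction. That strip cannot then be crossed lengthwise by both $\omega^+$ and $\omega^-$. So $\mu(\mathcal G^c)\le32\eta$.

Proposition 6 gives $\eta\ge1/34$. Now apply (6.1).

**Step 2: a reflection estimate.** Let $a\in\{\frac12,1\}$. Let $\mathcal A$ be an increasing event depending on the heights in $\Lambda_r$. Suppose that, for every $h$, at least one of $h$ and $2a-h$ lies in $\mathcal A$. We claim that, as $\varepsilon\to0$,
$$\mu(\mathcal A)\ge\tfrac14e^{-5}\mu(O_a)^2-o(1).\tag{6.2}$$

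Let $\mu'$ be $\mu$ tilted by $\exp(2\varepsilon a\sum_{\Lambda_{3r}}h)$. Its single-site weights in $\Lambda_{3r}$ are $e^{-\varepsilon(h_x-a)^2}$.

Put $O'=O_a\cap\{\min_{\Lambda_{3r}}h\ge2-K\}$. Since $h$ dominates $-h$ and $K\ge\varepsilon^{-2}$, inequality (2.1) for a single site gives $\mu(O')=\mu(O_a)-o(1)$. Positive association gives $\mu'(O')\ge\mu(O')$.

Reflect all clusters of $\omega^{>a}\cup\omega^{<a}$ that meet $\Lambda_r$ but not the boundary of $\Lambda_{3r}$. This is an involution. On $O'$ it preserves the $\mu'$-weight, and the result is at least $2a-h$ on $\Lambda_r$. It therefore maps $O'\setminus\mathcal A$ into $\mathcal A$, and $\mu'(\mathcal A)\ge\frac12\mu'(O')$.

The normalising constant of the tilt is at least $1$, by Jensen's inequality. The Cauchy–Schwarz inequality and (2.1) with $t=2a$ then give $\mu'(\mathcal A)^2\le e^5\mu(\mathcal A)$. This proves (6.2).

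**Step 3: fluctuations at one scale.** Apply (6.2) with $a=\frac12$ to the event that $\omega^{<1}$ fails to cross $\Lambda_r$ in at least one of the two directions. The hypothesis holds because a path with $h\le0$ cannot meet a path with $h\ge1$. By symmetry, $\mu(\omega^{<1}\in\mathcal C(r,r))\le1-c_2$. So (6.1) gives $\mu(O_1)\ge c_3$.

Let $\bar h_R$ denote the average of $h$ over $\{1,\dots,R\}^2$. Applying (6.2) with $a=1$ gives $\mu(\bar h_r\ge1)\ge c_4$.

On the other hand, (2.1) with $t=1$ gives
$$\mu(\bar h_R\ge\lambda)\le e^{-\varepsilon R^2(2\lambda-5/4)}.\tag{6.3}$$
Take $R=Lr$, with $L$ a large absolute integer. Then
$$\mu\big((\bar h_R-\tfrac34)^+\big)\le\frac1{2\varepsilon R^2}\le\frac{c_4}8,\qquad\text{whereas}\qquad\mu\big((\bar h_r-\tfrac34)^+\big)\ge\frac{c_4}4 .$$
Since $\bar h_r-\bar h_R$ is centred, its variance is at least $c_4^2/64$.

**Step 4: all smaller scales.** Use Proposition 5 with $F$ the identity. Let $\phi$ be the difference of the uniform probability vectors on $\{1,\dots,r/2\}^2$ and $\{1,\dots,R/2\}^2$. Then $\bar h_r-\bar h_R$ is the average of four translates of $\sum_x\phi(x)h_{2x}$. Hence $\int|\hat\phi|^2S\,dp\ge c_4^2/64$.

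We have $|\hat\phi(p)|\le CR|p|$ and $\int|\hat\phi|^2dp\le C/r^2$. Apply (3.1) with $t=1/r$, using the first estimate on $\|p\|_\infty\le1/r$ and the second elsewhere. This gives
$$\int|\hat\phi|^2S\,dp\le CL^2s(1/r).$$
So $s(1/r)\ge c_5$. By (3.2) and the monotonicity of $s$,
$$S(p)\ge c_6|p|^{-2}\qquad\text{for }1/r\le\|p\|_1<\pi/2 .$$
By (3.3), $S(p)\le CM^2|p|^{-2}$ almost everywhere.

Let $\nu$ be a subsequential limit of the gradient laws of $\mu_\varepsilon$ as $\varepsilon\to0$. Put $\Gamma(x)=\nu((h_x-h_0)^2)$. Since
$$\mu\big((h_{2x}-h_0)^2\big)=2\int(1-\cos p\cdot x)S(p)\,dp,$$
the two bounds on $S$ give
$$c\log(1+|x|)\le\Gamma(2x)\le CM^2\log(1+|x|).$$
The lower bound extends to all points because $\Gamma(2x)\le4\Gamma(x)$. The upper bound extends by the Lipschitz property.

**Step 5: identifying the limit.** Apply (6.3) with $\lambda=1$ and side length $\lceil\varepsilon^{-3/4}\rceil$. Together with the Lipschitz property and the domination of $-h$ by $h$, it shows that $\varepsilon h_0\to0$ in probability. The quadratic weight and the cutoff $K$ therefore disappear from all local conditional laws. So $\nu$ is an invariant gradient Gibbs measure for uniform $M$-Lipschitz functions.

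If $(u_1,u_2)$ is the slope of a random ergodic component of $\nu$, Jensen's inequality gives $\Gamma(je_i)\ge j^2\,\mathbb Eu_i^2$. The logarithmic upper bound forces the slope to vanish almost surely. By uniqueness, $\nu=\nu_M$. This proves the variance bounds.

If there were an invariant Gibbs measure, an ergodic component of it would have finite variance and gradient law $\nu_M$. This contradicts $\Gamma(x)\to\infty$.

Finally, on an even torus, reflection through a column gives $\mathbb E[(h_{je_1}-h_0)(h_{-je_1}-h_0)]\ge0$. Hence
$$\mathbb E(h_{2je_1}-h_0)^2\le2\,\mathbb E(h_{je_1}-h_0)^2,$$
and likewise in direction $e_2$. The variance thus grows at most linearly along powers of two. By the same Jensen argument, the ergodic components of any local limit have slope zero. So every local limit equals $\nu_M$. ∎
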